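# Cell-like maps on 4-manifolds can raise dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a cell-like map from $S^4$, and from any other 4-manifold, onto an infinite-dimensional space. This settles the cell-like mapping problem for manifolds in the one dimension that remained open. More generally, every compactum $X$ with $\dim_{\mathbb Z}(X\times X)\le 3$ is a cell-like image of a compact subset of $\mathbb R^4$. The proof combines extension theory for nilpotent groups with Casson's finger moves.

## 1. Introduction

A *compactum* is a compact metric space. A nonempty compactum is *cell-like* if, for some (equivalently, every) embedding in an ANR, it is null-homotopic in each of its neighbourhoods. A proper map is *cell-like* if all its fibres are. The cell-like mapping problem asks whether the image of an $n$-manifold under a cell-like map can have dimension greater than $n$. For its role in manifold topology see [La] and [Da1].

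### Previous results

- For $n\le 3$ the answer is no. The case $n\le2$ is classical, and $n=3$ is due to Kozlowski and Walsh [KW].
- By the Edwards–Walsh theorem [Wa], a compactum with integral cohomological dimension $\dim_{\mathbb Z}\le k$ is a cell-like image of a compactum of dimension $\le k$. The latter embeds in $\mathbb R^{2k+1}$. Dranishnikov [Dr1] found an infinite-dimensional compactum with $\dim_{\mathbb Z}=3$, so the answer is yes for $n\ge7$. He later obtained $n=6$ [Dr2].
- Dydak and Walsh [DW] found an infinite-dimensional compactum with $\dim_{\mathbb Z}=2$, so the answer is yes for $n\ge5$.
- For $n=4$, Mitchell, Repovš and Ščepin [MRS] gave a general position criterion for the image to be finite-dimensional. To my knowledge the problem itself has remained open.

### New results

**Theorem A.** *Every 4-manifold admits a cell-like map onto an infinite-dimensional separable metric space. The nondegenerate fibres can be confined to a compactum of dimension at most two inside any prescribed open ball.*

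**Corollary.** *A cell-like map on an $n$-manifold can raise dimension if and only if $n\ge4$.*

Theorem A follows by applying the next theorem to the Dydak–Walsh compactum.

**Theorem B.** *Let $X$ be a compactum with $\dim_{\mathbb Z}(X\times X)\le3$. For every map $u\colon X\to\mathbb R^4$ and every $\varepsilon>0$ there are a compactum $F\subset\mathbb R^4$ with $\dim F\le2$ and a cell-like map $\varphi\colon F\to X$ such that $|u\varphi(y)-y|<\varepsilon$ for all $y\in F$.*

The hypothesis cannot be weakened to $\dim_{\mathbb Z}X\le2$; see the remark at the end of §5. For finite-dimensional $X$ it is known that $\varphi$ can be taken to be a homeomorphism, by work of Dranishnikov, Repovš and Ščepin [DRS] and of Spież.

Theorem B cannot be deduced from that case by choosing a suitable resolution. A 2-dimensional compactum whose square has dimension 3 has rational dimension one, and cell-like maps do not raise the dimension of such a compactum (Daverman [Da2]; see the introduction of [Le1]).

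### Method

The starting point is the extension theory of nilpotent groups in Appendix A of Cencelj, Dydak, Smrekar, Vavpetič and Virk [CDSVV]. They show that suitable bounds $\dim_C X\le1$ for abelian groups $C$ force $K(G,1)$ to be an absolute extensor for $X$, for large classes of nilpotent groups $G$. Section 3 proves the relative version that we need.

We approximate $X$ by a 2-complex mapped generically to $\mathbb R^4$. At each double point we replace one sheet by a cell attached with degree $m$, and the other by the mapping cylinder of a degree $m$ map of circles. These replacements, familiar from the examples of Pontryagin and Boltyanskii, can be made disjoint. However, they create large fundamental groups.

Section 4 uses Casson's finger moves [Ca] to impose relations of the kind that define Milnor's link groups [Mi]. The relevant groups then become nilpotent, **of class bounded independently of $m$**. Each finger move makes one small disc meet only itself, along a null-homotopic path. This allows the construction to be iterated, and makes the fibres of the limit cell-like (§5).

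## 2. Quoted results

Cohomology is Čech cohomology. We write $\dim_C X\le k$ if $H^i(X',X'';C)=0$ for all $i>k$ and all closed sets $X''\subset X'\subset X$. Always $\dim_CX\le\dim_{\mathbb Z}X$; see [Dr3]. Besides elementary PL topology and obstruction theory, we use the following results.

1. **Edwards–Walsh** [Wa]. If $X$ is a compactum with $\dim_{\mathbb Z}X\le2$, there is a cell-like map $Z\to X$ from a compactum with $\dim Z\le2$.
2. **Dydak–Walsh** [DW]; see also [Le2]. There is a compactum $X$ with $\dim X=\infty$, $\dim_{\mathbb Z}X=2$ and $\dim_{\mathbb Z}(X\times X)=3$.
3. **Vietoris–Begle.** A cell-like map of compacta induces isomorphisms, with any coefficients, from the cohomology of a closed pair to that of its preimage.
4. **Nilpotent groups** [Ro]. Let $G=\Gamma_1G\supset\Gamma_2G\supset\cdots$ be the lower central series.
   - $\Gamma_kG/\Gamma_{k+1}G$ is a quotient of the $k$-th tensor power of the abelianization of $G$.
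   - The torsion elements of a nilpotent group form a subgroup.
   - Finitely generated nilpotent groups are finitely presented.
   - (Fitting) A group generated by $c$ abelian normal subgroups is nilpotent of class at most $c$.

From now on $X$ is a nonempty compactum with $\dim_{\mathbb Z}(X\times X)\le3$.

**Lemma 2.1.** *If the abelian group $C$ is torsion or divisible, then $\dim_CX\le1$. Moreover $\dim_{\mathbb Z}X\le2$.*

*Proof.* Let $C$ be a field. By the Künneth formula, a nonzero class of degree $i\ge2$ on a closed pair in $X$ would give a nonzero class of degree $2i\ge4$ on a closed pair in $X\times X$. So $\dim_CX\le1$ for $C=\mathbb Q$ and $C=\mathbb Z/p$.

The class of groups with $\dim_CX\le1$ is closed under extensions and direct limits. It therefore contains all torsion groups and all rational vector spaces, and hence all divisible groups. The last claim follows from the sequence $0\to\mathbb Z\to\mathbb Q\to\mathbb Q/\mathbb Z\to0$. ∎

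Fix a cell-like map $q\colon Z\to X$ from a compactum with $\dim Z\le2$.

## 3. Maps to complexes with nilpotent fundamental groups

Let $L$ be a finite simplicial complex. An *$L$-space* is a space $S$ covered by subspaces $S_\sigma$, one for each simplex $\sigma$ of $L$, with $S_\tau\subset S_\sigma$ whenever $\tau\subset\sigma$. An *$L$-map* $S\to S'$ is a map taking each $S_\sigma$ into $S'_\sigma$.

An *$L$-complex* is a CW complex $S$ whose cells are labelled by simplices of $L$, so that the cells labelled by faces of $\sigma$ form a nonempty connected subcomplex $S_\sigma$. Examples are $L$ itself and its 2-skeleton
$$K=L^{(2)},\qquad K_\sigma=\sigma^{(2)}.$$
Each $K_\sigma$ is simply connected.

Fix a map $\kappa\colon X\to L$, and make $Z$ an $L$-space by setting $Z_\sigma=(\kappa q)^{-1}(\sigma)$. Put $Z_{\partial\sigma}=(\kappa q)^{-1}(\partial\sigma)$. Lemma 2.1 and the Vietoris–Begle theorem give
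$$H^2(Z_\sigma,Z_{\partial\sigma};C)=0\quad\text{if $C$ is torsion or divisible.}\tag{3.1}$$

**Lemma 3.1.** *Let $p\colon S\to S'$ be an $L$-map of $L$-complexes. Suppose that each homomorphism $\pi_1S_\sigma\to\pi_1S'_\sigma$ is a finite composite of epimorphisms whose kernels are central and either torsion or divisible. If there is an $L$-map $g'\colon Z\to S'$, then there is an $L$-map $Z\to S$.*

*Proof.* By induction on $\dim\sigma$, attach cells of dimension $\ge3$ with label $\sigma$ to obtain $L$-complexes $\bar S\supset S$ and $\bar S'\supset S'$ in which all $\bar S_\sigma$ and $\bar S'_\sigma$ are aspherical. The fundamental groups do not change, and $p$ extends to an $L$-map $\bar S\to\bar S'$.

We construct an $L$-map $g\colon Z\to\bar S$, together with a homotopy $pg\simeq g'$ through $L$-maps, by induction over the simplices of $L$. Suppose both are given on $Z_{\partial\sigma}$. Together they form a lift of $g'|Z_{\partial\sigma}$ to the mapping path fibration of $\bar S_\sigma\to\bar S'_\sigma$. We must extend this lift over $Z_\sigma$.

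A central extension with kernel $C$ induces on classifying spaces a principal fibration with fibre $K(C,1)$, classified by a map to $K(C,2)$. Our fibration is thus equivalent to a finite tower of such fibrations. At each stage the only obstruction to extending the lift lies in $H^2(Z_\sigma,Z_{\partial\sigma};C)$, which vanishes by (3.1). Borsuk's homotopy extension theorem allows us to work up to homotopy here. This completes the induction.

It remains to push $g$ into the 2-skeleton of $\bar S$, which lies in $S$. The image of $g$ lies in a finite subcomplex. Let $e$ be a cell of that subcomplex of top dimension $k\ge3$, and let $D\subset e$ be a small closed ball. Since $\dim Z\le k-1$, the map $g^{-1}(\partial D)\to\partial D$ extends over $g^{-1}(D)$. Change $g$ accordingly, and then push it radially out of $e$. Points move only within the closure of $e$, so the result is again an $L$-map. Repeat this finitely many times. ∎

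Now choose $2n$ disjoint PL discs in the interiors of triangles of $K$. Call them the *marked discs*, and denote their boundaries by $\alpha_1,\beta_1,\dots,\alpha_n,\beta_n$. Let $K^\circ$ be $K$ with the interiors of the marked discs removed. For $m\ge1$, form $K[m]$ from $K^\circ$ by attaching, for each $i$:

- a 2-cell $A_i$, along an $m$-fold covering of $\alpha_i$;
- the mapping cylinder $B_i$ of an $m$-fold covering $\beta_i\to\delta_i$, where $\delta_i$ is a new circle.

Thus $\alpha_i^m=1$ and $\beta_i=\delta_i^m$ up to homotopy. Label each new piece by the triangle that contained the corresponding marked disc. Then $K[m]$ is an $L$-complex.

**Proposition 3.2.** *For every $c\ge0$ there is an $m\ge1$ with the following property. Let $K[m]\to R$ be an $L$-map to an $L$-space such that, for each $\sigma$, the image of $\pi_1K[m]_\sigma\to\pi_1R_\sigma$ is nilpotent of class at most $c$. Then there is an $L$-map $Z\to R$.*

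*Proof.* For an $L$-complex $S$, form $S^{\rm nil}$ as follows. For each $\sigma$, attach a 2-cell with label $\sigma$ along every edge loop of $S_\sigma$ that represents an element of $\Gamma_{c+1}\pi_1S_\sigma$. Then
$$\pi_1S^{\rm nil}_\sigma=\pi_1S_\sigma/\Gamma_{c+1}\pi_1S_\sigma .$$
Every $L$-map $S\to S'$ of $L$-complexes extends to an $L$-map $S^{\rm nil}\to S'^{\,\rm nil}$. Likewise, a map $K[m]\to R$ as in the statement extends to an $L$-map $K[m]^{\rm nil}\to R$. So it suffices to find $m$ and an $L$-map $Z\to K[m]^{\rm nil}$.

*Choice of $m$.* Let $K'[m]$ be obtained from $K$ by replacing only the discs bounded by the $\beta_i$ with the cylinders $B_i$. Define $K'[\infty]$ in the same way, using instead of $B_i$ the infinite mapping telescope of
$$\beta_i=S^1\xrightarrow{\,2\,}S^1\xrightarrow{\,3\,}S^1\xrightarrow{\,4\,}\cdots .$$
This telescope has fundamental group $\mathbb Q$.

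Since $K_\sigma$ is simply connected, $\pi_1K'[\infty]_\sigma$ is normally generated by images of $\mathbb Q$. Its abelianization is therefore divisible, and so are all its lower central quotients. Choose an $L$-map $K'[\infty]^{\rm nil}\to L$, which exists because simplices are contractible. Lemma 3.1, with $g'=\kappa q$, gives an $L$-map $Z\to K'[\infty]^{\rm nil}$.

Let $S_k\subset K'[\infty]$ be obtained by cutting off the telescopes after the map of degree $k$. Then $K'[\infty]^{\rm nil}$ is the increasing union of the subcomplexes $S_k^{\rm nil}$. By compactness, $Z$ maps into one of them. A finite telescope is homotopy equivalent, relative to its first circle, to the mapping cylinder of the composite map. With $m=k!$ we thus obtain an $L$-map $Z\to K'[m]^{\rm nil}$.

*Passage to $K[m]$.* Map $K[m]\to K'[m]$ by sending each $A_i$ into the disc bounded by $\alpha_i$. The induced homomorphism
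$$G=\pi_1K[m]^{\rm nil}_\sigma\longrightarrow\pi_1K'[m]^{\rm nil}_\sigma$$
is onto, and its kernel $H$ is normally generated by those $\alpha_i$ that lie in $K_\sigma$. These elements have finite order and $G$ is nilpotent, so $H$ is a torsion group. Dividing successively by the subgroups $H\cap\Gamma_jG$ factors the homomorphism into epimorphisms with central torsion kernels. Lemma 3.1 now gives an $L$-map $Z\to K[m]^{\rm nil}$. ∎

## 4. Removing double points in $\mathbb R^4$

This section does not involve $X$. Loops, links and singular discs are PL. We begin with two classical facts about link homotopy.

**Lemma 4.1.**

(a) *Let $(\alpha,\beta)$ be a Hopf link in $S^3$ and let $m\ge1$. There is a homotopy from the pair of loops $(\alpha^m,\beta)$ to the pair $(\alpha,\beta^m)$ during which the two loops stay disjoint from each other.*

(b) *Let $\Lambda$ be a link in the boundary of a 4-ball $\Theta$. Let $\ell$ be a loop in $\partial\Theta\setminus\Lambda$ having linking number zero with each component of $\Lambda$. Then the components of $\Lambda$ bound singular discs in $\Theta$ that meet $\partial\Theta$ only in $\Lambda$, and $\ell$ bounds a singular disc in $\Theta$ disjoint from them.*

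*Proof.* By changing its self-crossings, any loop in a link complement can be homotoped there to an unknot. In the complement of an unknot, a loop is determined up to homotopy by its linking number.

(a) Homotope $\alpha^m$ in $S^3\setminus\beta$ to an unknot $\alpha'$. In $S^3\setminus\alpha'$, homotope $\beta$ to the $m$-th power of a suitably oriented meridian $\beta'$ of $\alpha'$. The Hopf links $(\alpha',\beta')$ and $(\alpha,\beta)$ have the same linking number, so they are isotopic.

(b) Homotope $\ell$ in $\partial\Theta\setminus\Lambda$ to an unknot $\ell'$. Each component of $\Lambda$ is null-homotopic in $\partial\Theta\setminus\ell'$. Move inwards through a collar of $\partial\Theta$, keeping $\ell'$ fixed and shrinking those components to points. Then span $\ell'$ by a disc deeper in the ball. ∎

Call $h\colon K\to\mathbb R^4$ *generic* if it is linear on the simplices of a subdivision, and its only singularities are finitely many transverse double points
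$$c_i=h(a_i)=h(b_i),\qquad i=1,\dots,n,$$
with $a_i$ and $b_i$ interior to triangles of that subdivision. For $y\in h(K)$ put
$$\operatorname{St}(y)=\bigcup\{h(K_\sigma): y\in h(K_\sigma)\}.$$
Fix a metric on $K$, and write $O_\eta(\cdot)$ for open $\eta$-neighbourhoods.

**Proposition 4.2.** *Let $h\colon K\to\mathbb R^4$ be generic with $n$ double points, and let $\eta>0$. One can choose marked discs around the points $a_i,b_i$ so that the following holds. For every $m\ge1$ there are a compact polyhedron $R\subset\mathbb R^4$ of dimension $\le2$ with the structure of an $L$-space, an $L$-map $f\colon K[m]\to R$, and a map $\rho\colon R\to K$ such that:*

(i) *the image of $\pi_1K[m]_\sigma\to\pi_1R_\sigma$ is nilpotent of class at most $2n$, for each $\sigma$;*

(ii) *$\rho(R_\sigma)\subset O_\eta(K_\sigma)$ for each $\sigma$;*

(iii) *the inclusion $R\to\mathbb R^4$ is homotopic to $h\rho$ by a homotopy in which the track of each point $y$ lies in $O_\eta(\operatorname{St}(h\rho(y)))$.*

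*Proof.* Around the points $c_i$ choose disjoint small parallelepipeds $\Omega_i\cong[-1,1]^2\times[-1,1]^2$, each meeting $h(K)$ in the two coordinate squares. The preimages of these squares are the marked discs, with $\alpha_i$ surrounding $a_i$ and $\beta_i$ surrounding $b_i$.

Take the $\Omega_i$ of diameter less than $\eta$. Take them also so small that there is a map $\theta\colon K\to K$ which preserves every simplex, collapses the marked discs to the points $a_i$ and $b_i$, and satisfies $|h\theta-h|<\eta$.

Identify $K^\circ$ with its homeomorphic image under $h$. Then $(\alpha_i,\beta_i)$ is a Hopf link in $\partial\Omega_i$. Fix $m$.

**Step 1. A model at each double point.**

Form an $L$-complex $P$ from $K[m]$ by attaching a disc, called a *cap*, along each $\alpha_i$ and each $\delta_i$. The caps receive the labels of $A_i$ and $B_i$ respectively. They kill $\alpha_i$ and $\delta_i$, and hence $\beta_i$. Therefore
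$$\pi_1P_\sigma\cong\pi_1K_\sigma=1 .$$

We extend the inclusion of $K^\circ$ to a PL map $f_0\colon P\to\mathbb R^4$, dropping the index $i$ for the moment. Write $\Omega=\Omega'\cup(S^3\times[0,2])$, where $\Omega'$ is a smaller concentric copy of $\Omega$, $S^3\times\{2\}=\partial\Omega$, and the coordinate squares meet the collar in $(\alpha\cup\beta)\times[0,2]$.

- In $S^3\times[1,2]$, let $A$ run along $\alpha^m\times[1,2]$ and let $B$ run along $\beta\times[1,2]$.
- In $S^3\times[0,1]$, let them follow the trace of the homotopy of Lemma 4.1(a), reaching $(\alpha,\beta^m)$ at level $0$. Here $B$ ends, with $\delta$ mapped to $\beta\times\{0\}$.
- Complete $A$ by the coordinate square of $\Omega'$ bounded by $\alpha\times\{0\}$. Map the cap on $\delta$ to the other coordinate square of $\Omega'$.
- Map the cap on $\alpha$ to $\alpha\times[\frac32,2]$ together with a disc in $S^3\times\{\frac32\}$ that meets $\beta\times\{\frac32\}$ transversally in one point.

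Call the image of $A$ and the cap on $\alpha$ the *$a$-part*. Call the image of $B$ and the cap on $\delta$ the *$b$-part*. The two parts meet in exactly two points: the cap on $\alpha$ crosses $B$ once, and the cap on $\delta$ crosses $A$ once. Note also that
$$f_0(P_\sigma)\subset O_\eta(h(K_\sigma)).\tag{4.1}$$

Number all these crossings $j=1,\dots,2n$. The preimage of a small ball around crossing $j$ consists of two discs: a disc $\Delta_j$ inside a cap, and a disc $E_j$ inside some $A_i$ or $B_i$. Both are embedded by $f_0$, and we use the same letters for their images. These images meet transversally at their centres. The circle $\mu_j=\partial\Delta_j$ is a meridian of $E_j$. Put
$$P^\circ=P\setminus\bigcup_j\operatorname{int}\Delta_j\ \supset K[m],\qquad 
T=f_0\Bigl(P\setminus\bigcup_j\operatorname{int}E_j\Bigr).$$
Then $T\cap E_j$ consists of $\partial E_j$ and the centre of $E_j$.

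The set $T\cap\Omega_i$ is the *disjoint* union of two compact sets, namely what remains of the $a$-part and what remains of the $b$-part. So we can define a continuous map $\rho_0\colon T\to K$ to be $\theta$ on $K^\circ$, and to be the constants $a_i$ and $b_i$ on these two sets. It sends $f_0(P_\sigma\setminus\bigcup_j\operatorname{int}E_j)$ into $K_\sigma$, and it satisfies
$$|h\rho_0(y)-y|<\eta.\tag{4.2}$$
Extend $\rho_0$ to an open neighbourhood $W$ of $T$ in $\mathbb R^4$ on which (4.2) still holds.

**Step 2. The relations to be imposed.**

Since $P_\sigma$ is simply connected, $\pi_1P^\circ_\sigma$ is normally generated by those $\mu_j$ for which $\Delta_j\subset P_\sigma$. For these $j$ consider all relators
$$r=[\mu_j,\;w\mu_jw^{-1}],\tag{4.3}$$
where $w$ is a loop in $P^\circ_\sigma$ based at a point of $\mu_j$. Modulo these relators, each $\mu_j$ has abelian normal closure. By Fitting's theorem, the quotient group is nilpotent of class at most $2n$.

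The group $\pi_1P^\circ_\sigma$ is finitely generated, so this quotient is finitely presented. Hence finitely many of the relators (4.3) already define it. Choose such a finite set for each $\sigma$. We may take the loops $w$ to be PL and disjoint from all the discs $E_l$.

**Step 3. Finger moves.**

We treat the chosen relators one at a time. For a relator $r$ as in (4.3), we construct a 4-ball $\Theta_r$, alter the map of $E_j$ inside $\Theta_r$, and construct a singular disc $D_r\subset W$ bounded by $f_0(r)$. Write $E'_l$ for the current image of the $l$-th disc; $E_l$ continues to denote its original image. We maintain two conditions.

1. The balls are pairwise disjoint and miss $T$. The ball $\Theta_r$ meets $E_j$ in two discs and misses $E_l$ for $l\ne j$.
2. Every $D_r$ misses every $E'_l$.

Let $r=[\mu_j,w\mu_jw^{-1}]$ be the next relator, chosen for the simplex $\sigma$. The compact set $\Delta_j\cup f_0(w)$ lies in $T$, so it misses the earlier balls. It meets $\bigcup_lE_l$ only in the centre of $E_j$. Choose an open neighbourhood $V\subset W$ of this set that misses the earlier balls, the circle $\partial E_j$, and all $E_l$ with $l\neq j$, and that satisfies
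$$V\subset O_\eta(h(K_\sigma)),\qquad \rho_0(V)\subset O_\eta(K_\sigma).\tag{4.4}$$
Inside $V$, the set $\bigcup_l E'_l$ coincides with $E_j$.

Consider the path that starts at the centre of $\Delta_j$, runs along a radius to the base point of $w$, follows $f_0(w)$, and returns along the radius. The union of $T$ and the earlier discs $D_{r'}$ is a polyhedron of dimension $\le2$ that meets $\operatorname{int}E_j$ only in its centre. Perturb the path slightly into general position, sliding its endpoints within $E_j$ and keeping its interior off $E_j$. We get an embedded arc $\gamma_r\subset V$ that misses this polyhedron and meets $E_j$ exactly in its two endpoints.

Let $\Theta_r\subset V$ be a thin second derived neighbourhood of $\gamma_r$, in a triangulation having $\gamma_r$ and $E_j$ as subcomplexes. It is a 4-ball that satisfies condition 1 and misses the earlier discs $D_{r'}$.

Take small meridians of $E_j$ at the two ends of $\gamma_r$, and join them to a common base point along $\gamma_r$. They represent $\mu_j$ and $w\mu_jw^{-1}$ in $\pi_1(V\setminus E_j)$. Thus $f_0(r)$ is freely homotopic in $V\setminus E_j$ to the commutator of two loops in $\Theta_r\setminus E_j$. Since $2+1<4$, we may assume that these loops and the homotopy miss $\gamma_r$.

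The radial retraction $\Theta_r\setminus\gamma_r\to\partial\Theta_r$ preserves the complement of $E_j$, and $f_0(r)\subset T$ lies outside $\Theta_r$. So we obtain a homotopy in $V\setminus(E_j\cup\operatorname{int}\Theta_r)$ from $f_0(r)$ to a loop $\ell$ that is a commutator in $\partial\Theta_r\setminus E_j$. In particular, $\ell$ has linking number zero with both components of $\Lambda=\partial\Theta_r\cap E_j$.

Apply Lemma 4.1(b). Replace the two discs $E_j\cap\Theta_r$ by the singular discs bounded by $\Lambda$. Let $D_r\subset V$ be the union of the homotopy above and the singular disc bounded by $\ell$. Then $D_r$ misses the new $E'_j$, and it misses the other $E'_l$ because $V$ does. The earlier discs $D_{r'}$ miss $\Theta_r$, so condition 2 is preserved.

**Step 4. Verification.**

When all the chosen relators have been treated, let $f\colon P^\circ\to\mathbb R^4$ be $f_0$ with the alterations made on the discs $E_j$. Let $R_\sigma$ be the union of $f(P^\circ_\sigma)$ and the discs $D_r$ for the relators chosen for $\sigma$ and its faces. Let $R=\bigcup_\sigma R_\sigma$. Since $K[m]\subset P^\circ$, property (i) follows from Step 2.

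The polyhedron $R$ is the union of the sets $E'_j$ and the compact set
$$R^0=f_0\Bigl(P^\circ\setminus\bigcup_j\operatorname{int}E_j\Bigr)\cup\bigcup_rD_r\ \subset W .$$
By condition 1, the $E'_j$ are pairwise disjoint. The centres of the discs $\Delta_j$ are not in $P^\circ$, so conditions 1 and 2 give $E'_j\cap R^0=\partial E_j$. The map $\rho_0$ is constant on $\partial E_j$. Define $\rho$ to be $\rho_0$ on $R^0$, and to be the constant $\rho_0(\partial E_j)$ on $E'_j$.

This map is continuous, and $\rho f(P^\circ_\sigma)\subset K_\sigma$. Together with (4.4), this proves (ii).

For (iii), fix $j$ and suppose $E_j\subset\Omega_i$, so that $h\rho(E'_j)=c_i$. Put $O=O_\eta(\operatorname{St}(c_i))$. If a relator $r$ with index $j$ was chosen for $\sigma$, then $\Delta_j\subset P_\sigma$, and hence $c_i\in h(K_\sigma)$. By (4.1) and (4.4), both $f_0(P_\sigma)$ and the neighbourhood $V$ used for $r$ lie in $O$.

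Now $E'_j\subset E_j\cup\bigcup_r\Theta_r$, where $r$ runs over the relators with index $j$. This union lies in $O$ and strongly deformation retracts to $E_j\cup\bigcup_r\gamma_r$. Each $\gamma_r$ is a perturbation, within $V$, of the image of a loop in the simply connected complex $P_\sigma$. So it is homotopic in $O$, relative to its endpoints, to a path in $E_j$. Hence $E'_j$ can be deformed into $E_j$ within $O$, keeping $\partial E_j$ fixed.

Perform these deformations for all $j$, keeping $R^0$ fixed. The resulting map is within $\eta$ of $h\rho$, by (4.2) and because $\operatorname{diam}\Omega_i<\eta$. Finish with the straight-line homotopy to $h\rho$. This proves (iii). ∎

## 5. Proofs of the theorems

Embed $X$ in a Hilbert space $\mathbb H$. An *$\varepsilon$-model* is a triple $(N,\phi,g)$ consisting of a compact set $N\subset\mathbb R^4$ and maps
$$\phi\colon N\to\mathbb H,\qquad g\colon Z\to\operatorname{int}N,\qquad\text{with }\ |\phi g-q|<\varepsilon .$$
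For such a model and $x\in X$, put
$$N(x)=\{y\in N: |\phi(y)-x|\le5\varepsilon\}.$$
This compact set is nonempty, since it contains $g(q^{-1}(x))$.

The next lemma is the usual approximate lifting property of cell-like maps.

**Lemma 5.1.** *For every $\varepsilon$-model there is $t_0>0$ with the following property. Let $J$ be a finite simplicial complex of dimension $\le3$ whose vertices are points of $X$, and in which the vertex set of each simplex has diameter $\le t_0$. Let $\iota\colon J\to\mathbb H$ be the linear extension of the inclusion of the vertices. Then there is a map $h\colon J\to\operatorname{int}N$ with $|\phi h-\iota|<\varepsilon$.*

*Proof.* Embed $Z$ in the Hilbert cube $Q$ and extend $g$ to $\bar g\colon Q\to\mathbb R^4$. For $x\in X$, let $U(x,t)$ be the open $t$-neighbourhood in $Q$ of $\{z\in Z:|q(z)-x|\le t\}$. If $|x-x'|\le t$, then $U(x',t)\subset U(x,2t)$.

Since the fibres of $q$ are cell-like and $X$ is compact, for each $t>0$ there is $s>0$ such that $U(x,s)$ is null-homotopic in $U(x,t)$ for all $x$. By uniform continuity, choose $t_3$ so that, for all $x$,
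$$\bar g(U(x,2t_3))\subset\{y\in\operatorname{int}N:|\phi(y)-x|<\varepsilon\}.$$
Then choose $t_2,t_1,t_0$ so that $2t_{k-1}\le t_k$ and $U(x,2t_{k-1})$ is null-homotopic in $U(x,t_k)$ for all $x$.

Send each vertex $v$ to a point of $q^{-1}(v)$. Extend over skeleta, mapping each $k$-simplex into $U(v,t_k)$ for one of its vertices $v$. This is possible because its boundary is already mapped into $U(v,2t_{k-1})$.

Let $h$ be the composite with $\bar g$. On each simplex, $|\phi h-v|<\varepsilon$ for every vertex $v$ of that simplex. By convexity, $|\phi h-\iota|<\varepsilon$. ∎

**Proposition 5.2.** *For every $\varepsilon$-model $(N,\phi,g)$ there is an $\varepsilon'$-model $(N',\phi',g')$, with $\varepsilon'\le\varepsilon/5$, such that:*

(a) *$N'\subset N$, and $|\phi'-\phi|<4\varepsilon$ on $N'$;*

(b) *for each $x\in X$, we have $N'(x)\subset N(x)$, and this inclusion is null-homotopic;*

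(c) *$N'$ retracts onto a polyhedron of dimension $\le2$ by a map moving points less than $\varepsilon'$.*

*Proof.* Take $t_0$ from Lemma 5.1. Choose $\lambda>0$ with $24\lambda\le t_0$ and $10\lambda\le\varepsilon$, and put $\varepsilon'=2\lambda$. Let $X_0\subset X$ be a finite set whose open $\lambda$-balls cover $X$. Define two complexes with vertex set $X_0$:

- $L$, whose simplices are the subsets of diameter $\le2\lambda$;
- $J$, whose simplices are the subsets of diameter $\le24\lambda$ with at most four elements.

Then $K=L^{(2)}$ is a subcomplex of $J$. A partition of unity gives $\kappa\colon X\to L$ such that all vertices of the carrier of $\kappa(x)$ are within $\lambda$ of $x$.

Lemma 5.1 gives $h\colon J\to\operatorname{int}N$ with $|\phi h-\iota|<\varepsilon$. After a small perturbation, $h|K$ is generic; let $n$ be its number of double points. Choose $\eta>0$ so small that:

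- $O_\eta(h(K))\subset\operatorname{int}N$;
- $\phi$ takes $\eta$-close points to $\varepsilon/2$-close points;
- $\iota|K$ takes $\eta$-close points to $\lambda$-close points.

Now make three choices, in this order. Choose the marked discs by Proposition 4.2. Choose $m$ by Proposition 3.2, with $c=2n$. Finally take $R$, $f$ and $\rho$ from Proposition 4.2 for this $m$. By property (i) and Proposition 3.2, there is an $L$-map $g'\colon Z\to R$.

Let $z\in Z$ and let $\sigma$ be the carrier of $\kappa q(z)$. Then $g'(z)\in R_\sigma$, so $\rho g'(z)\in O_\eta(K_\sigma)$ by (ii). All of $\iota(K_\sigma)$ lies within $\lambda$ of $q(z)$. Therefore
$$|\iota\rho g'-q|<2\lambda=\varepsilon'.\tag{5.1}$$

Next we estimate the homotopy in (iii). Let $y\in R$ and $k=\rho(y)$. A point of $\operatorname{St}(h(k))$ has the form $h(k'')$, where $k'$ and $k''$ lie in a common $K_\sigma$ and $h(k')=h(k)$. Hence
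$$\begin{aligned}|\phi h(k'')-\iota k|&\le|\phi h(k'')-\iota k''|+|\iota k''-\iota k'|+|\iota k'-\phi h(k')|+|\phi h(k)-\iota k|\\&<3\varepsilon+2\lambda .\end{aligned}$$
So the track of $y$ lies in $\operatorname{int}N$, and along it $\phi$ stays within $3\varepsilon+2\lambda+\varepsilon/2<4\varepsilon$ of $\iota\rho(y)$.

Let $N'$ be a thin compact neighbourhood of $R$ with a retraction $\nu\colon N'\to R$ close to the identity. Put $\phi'=\iota\rho\nu$. By (5.1), $(N',\phi',g')$ is an $\varepsilon'$-model.

Take the straight-line homotopy from the inclusion of $N'$ to $\nu$, followed by the homotopy in (iii). If $N'$ is thin enough, then (c) holds, and we obtain a homotopy $H_t\colon N'\to N$ from the inclusion to $h\rho\nu$ with
$$|\phi H_t(y)-\phi'(y)|<4\varepsilon\quad\text{for all }y\in N'\text{ and all }t.\tag{5.2}$$
Taking $t=0$ gives (a).

For (b), fix $x\in X$. Since $5\varepsilon'\le\varepsilon$, inequality (5.2) shows that $H_t(N'(x))\subset N(x)$ for all $t$. It remains to show that $h\rho\nu|N'(x)$ is null-homotopic in $N(x)$.

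Let $\Sigma$ be the abstract simplex on the points of $X_0$ at distance at most $12\lambda$ from $x$. Its 3-skeleton $\Sigma^{(3)}$ is a subcomplex of $J$. Since $\varepsilon+12\lambda\le5\varepsilon$, we have $h(\Sigma^{(3)})\subset N(x)$.

If $y\in N'(x)$, then $|\iota\rho\nu(y)-x|\le10\lambda$, so all vertices of the carrier of $\rho\nu(y)$ belong to $\Sigma$. Thus $h\rho\nu|N'(x)$ factors as
$$N'(x)\xrightarrow{\ \rho\nu\ }\Sigma^{(2)}\hookrightarrow\Sigma^{(3)}\xrightarrow{\ h\ }N(x).$$
The middle map is null-homotopic, which proves (b). ∎

**Proof of Theorem B.** Choose $0<\varepsilon_0<\varepsilon/5$ and an embedding $e\colon X\to\ell^2$ with $|e|<\varepsilon_0$. Embed $X$ in $\mathbb H=\mathbb R^4\oplus\ell^2$ by $x\mapsto(u(x),e(x))$. Let $N_0$ be a closed ball containing $u(X)$ in its interior, and put $\phi_0(y)=(y,0)$ and $g_0=uq$. This is an $\varepsilon_0$-model.

Iterating Proposition 5.2 gives $\varepsilon_k$-models $(N_k,\phi_k,g_k)$ with $\varepsilon_{k+1}\le\varepsilon_k/5$. Let $N_\infty=\bigcap_kN_k$. By (c), $N_\infty$ admits maps with arbitrarily small fibres to polyhedra of dimension $\le 2$, so $\dim N_\infty\le2$. By (a), the maps $\phi_k$ converge uniformly on $N_\infty$ to a map $\phi_\infty$, and
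$$|\phi_\infty-\phi_k|\le4\varepsilon_k\left(1+\tfrac15+\tfrac1{25}+\cdots\right)=5\varepsilon_k.\tag{5.3}$$

Put $F=\phi_\infty^{-1}(X)$ and $\varphi=\phi_\infty|F$. For $x\in X$ we have
$$\varphi^{-1}(x)=\bigcap_kN_k(x).$$
The inclusion $\subset$ follows from (5.3), and the inclusion $\supset$ from $\varepsilon_k\to0$.

The $N_k(x)$ are nested nonempty compacta, so the fibre is nonempty. Every neighbourhood of the fibre in $\mathbb R^4$ contains some $N_k(x)$, and by (b) the fibre is null-homotopic in $N_k(x)$. Hence $\varphi$ is cell-like. Finally, (5.3) with $k=0$ gives $|u\varphi(y)-y|\le5\varepsilon_0<\varepsilon$. ∎

**Proof of Theorem A.** Let $X$ be the Dydak–Walsh compactum, and take $\varphi\colon F\to X$ from Theorem B. Identify $\mathbb R^4$ with the prescribed open ball in the 4-manifold $M$.

Decompose $M$ into the fibres of $\varphi$ and the points of $M\setminus F$. This is an upper semicontinuous decomposition into cell-like compacta. So the quotient $Y$ is separable and metrizable, and $M\to Y$ is a cell-like map [Da1]. The image of $F$ in $Y$ is homeomorphic to $X$. Therefore $\dim Y=\infty$. ∎

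The Corollary follows from Theorem A together with [KW] and [DW].

**Remark.** Theorem B fails under the weaker hypothesis $\dim_{\mathbb Z}X\le2$. Let $X$ be the 2-skeleton of the 6-simplex, linearly embedded in $\mathbb H$. Suppose that $q\colon Z\to X$ is cell-like with $Z\subset\mathbb R^4$ compact. Extending $q$ to a neighbourhood of $Z$ gives an $\varepsilon$-model for every $\varepsilon$. Lemma 5.1 uses only that $q$ is cell-like, so we may apply it to a fine subdivision of $X$. It yields a map $X\to\mathbb R^4$ under which disjoint simplices of $X$ have disjoint images. This contradicts the van Kampen–Flores theorem.

## References

[Ca] A. Casson, *Three lectures on new infinite constructions in 4-dimensional manifolds*, in: À la recherche de la topologie perdue, Progr. Math. 62, Birkhäuser, 1986.

[CDSVV] M. Cencelj, J. Dydak, J. Smrekar, A. Vavpetič, Ž. Virk, *Algebraic properties of quasi-finite complexes*, arXiv:math/0509582.

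[Da1] R. J. Daverman, *Decompositions of Manifolds*, Academic Press, 1986.

[Da2] R. J. Daverman, *Hereditarily aspherical compacta and cell-like maps*, Topology Appl. 41 (1991), 247–254.

[Dr1] A. N. Dranishnikov, *On a problem of P. S. Aleksandrov*, Math. USSR-Sb. 63 (1989), 539–545.

[Dr2] A. N. Dranishnikov, *K-theory of Eilenberg–Mac Lane spaces and cell-like mapping problem*, Trans. Amer. Math. Soc. 335 (1993), 91–103.

[Dr3] A. N. Dranishnikov, *Cohomological dimension theory of compact metric spaces*, arXiv:math/0501523.

[DRS] A. N. Dranishnikov, D. Repovš, E. V. Ščepin, *On intersections of compacta of complementary dimensions in Euclidean space*, Topology Appl. 38 (1991), 237–253.

[DW] J. Dydak, J. J. Walsh, *Infinite dimensional compacta having cohomological dimension two: an application of the Sullivan conjecture*, Topology 32 (1993), 93–104.

[KW] G. Kozlowski, J. J. Walsh, *Cell-like mappings on 3-manifolds*, Topology 22 (1983), 147–151.

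[La] R. C. Lacher, *Cell-like mappings and their generalizations*, Bull. Amer. Math. Soc. 83 (1977), 495–552.

[Le1] M. Levin, *Cell-like resolutions preserving cohomological dimensions*, Algebr. Geom. Topol. 3 (2003), 1277–1289.

[Le2] M. Levin, *A dimensional property of Cartesian product*, arXiv:1212.2820.

[Mi] J. Milnor, *Link groups*, Ann. of Math. 59 (1954), 177–195.

[MRS] W. J. R. Mitchell, D. Repovš, E. V. Ščepin, *On 1-cycles and the finite dimensionality of homology 4-manifolds*, Topology 31 (1992), 605–623.

[Ro] D. J. S. Robinson, *A Course in the Theory of Groups*, 2nd ed., Springer, 1996.

[Wa] J. J. Walsh, *Dimension, cohomological dimension, and cell-like mappings*, in: Shape Theory and Geometric Topology, Lecture Notes in Math. 870, Springer, 1981, 105–118.
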